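\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cM{\mathcal M}
\def\cG{\mathcal G}
\def\cS{\mathcal S}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cH{\mathcal H}
\def\cU{\mathcal U}
\def\cR{\mathcal R}
\def\sV{\mathsf V}
\def\sZ{\mathsf Z}
\def\sY{\mathsf Y}
\def\sG{\mathsf G}
\def\sn{\mathsf n}
\def\sa{\mathsf a}
\def\bv{\mathbf v}
\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
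\def\dv{\operatorname{div}}
\def\jY{\langle Y\rangle}

\begin{document}

\centerline{\Large \bf Subcritical transition of plane Poiseuille flow}
\smallskip
\centerline{\Large \bf from perturbations of size $\nu^{3/2}$}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsection*{Abstract}

We study the transition threshold of plane Poiseuille flow in a periodic three dimensional channel with no slip walls, where this flow is linearly stable at small viscosity $\nu$. We prove that some perturbations of size $\nu^{3/2}$ in every Sobolev space drive the solution to a distance of order one from the laminar flow, in the presence of a force smaller than any prescribed power of $\nu$. Linear transient growth requires a size $\nu$ to do so. The exponent $3/2$ is the one predicted by Chapman. The proof goes through a secondary instability in a thin layer at the centre of the channel. This instability extinguishes itself, and leaves behind vortices which are larger than the initial ones by a factor $\nu^{-1/2}$.

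\section{Introduction}

This paper deals with the size of the perturbations which are able to move a channel flow away from its laminar state, at large Reynolds number $\nu^{-1}$.

\medskip

In $\Omega=\T\times(-1,1)\times\T$, where $\T=\R/2\pi\mathbb Z$, we consider the Navier Stokes equations driven by a constant pressure gradient,
\beq\label{NS1}
\partial_t u^\nu+(u^\nu\cdot\nabla)u^\nu+\nabla p^\nu-\nu\Delta u^\nu=2\nu e_1+f^\nu,
\eeq
\beq\label{NS2}
\nabla\cdot u^\nu=0,\qquad u^\nu=0\quad\hbox{on}\quad y=\pm1 .
\eeq
When $f^\nu=0$, plane Poiseuille flow
$$
U=(1-y^2,0,0)
$$
is a steady solution. In an infinitely long channel it is linearly unstable for small $\nu$ \cite{GGN}. The unstable waves are too long to fit in $\Omega$, where $U$ is linearly stable for small $\nu$ \cite{CDLZ}. The \emph{transition threshold problem} \cite{TTRD,BGM} asks for the exponent $\gamma$ such that perturbations much smaller than $\nu^\gamma$ stay small, whereas some larger ones do not.

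\medskip

Let us recall what is known.

\begin{itemize}

\item Streamwise vortices, or \emph{rolls}, of size $\eps$ create a streamwise perturbation, or \emph{streak}, of size $\eps/\nu$. This is the lift-up effect \cite{EP}. It gives a departure of order one when $\eps\sim\nu$.

\item Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} conjectured that nonlinear effects do better, namely that $\gamma>1$. For plane Couette flow and $H^2$ perturbations this is false: Chen, Wei and Zhang \cite{CWZ} proved stability for perturbations of size $c\nu$.

\item For Poiseuille flow, simulations suggested $\gamma=7/4$ \cite{LHR}. A formal analysis of the instability of streaks led Chapman \cite{Chapman} to $\gamma=3/2$, a scaling later reported in the experiment \cite{PSC}. Waleffe \cite{Wal2} objected that this analysis leaves out the feedback on the rolls. It gives the onset of an instability, which need not lead to a large perturbation.

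\item Chen, Ding, Lin and Zhang \cite{CDLZ} proved that, when $f^\nu=0$, perturbations of size $c\nu^{7/4}$ in $H^4$ remain small. They conjectured that the threshold is $3/2$.

\end{itemize}

We know of no published proof of a departure of order one starting from smooth data of size $o(\nu)$. We prove the following result.

\begin{theorem}\label{main}
There exist $\sigma_0>0$ and divergence free fields $u_0^\nu$, defined for small $\nu$, such that $u_0^\nu-U$ is smooth, compactly supported in $\Omega$, and
\beq\label{th1}
\|u_0^\nu-U\|_{H^k}\le C_k\,\nu^{3/2}\qquad\hbox{for every }k,
\eeq
with the following property. Let $N$ and $k$ be arbitrarily large. For $\nu$ small enough there exist a smooth force $f^\nu$, a global strong solution $u^\nu$ of \eqref{NS1}--\eqref{NS2} with initial data $u_0^\nu$, and a time $T^\nu\le 3\nu^{-1}$, such that
\beq\label{th2}
\sup_{t\ge0}\|f^\nu(t)\|_{H^k}\le\nu^N
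\eeq
and
\beq\label{th3}
\|u^\nu(T^\nu)-U\|_{L^2}\ge\sigma_0 .
\eeq
The force vanishes outside a time interval of length $O(\nu^{-3/5}\log\nu^{-1})$.
\end{theorem}

Neither $\sigma_0$ nor $u_0^\nu$ depends on $N$ and $k$. Thus, in the presence of a noise smaller than any given power of $\nu$, the conjecture of \cite{TTRD} holds for Poiseuille flow in every Sobolev space, and the threshold exponent is at least Chapman's $3/2$.

Let us state the limits of this result. A force of size $\nu^N$ is allowed, as in the instability theorems of \cite{BG,GN}. It seeds a wave and absorbs the error of an asymptotic expansion, and we do not know how to remove it. The conclusion is a departure of order one, not sustained turbulence. We prove nothing on the stability side.

\medskip

The solution goes through three stages.

First, rolls of size $\nu^{3/2}$ create a streak of size $\nu^{1/2}$. In the layer $|y|\lesssim\nu^{1/4}$ this streak is as large as the variation of $U$, and the local Reynolds number is of order one. We adjust the streak so that a wave living in this layer is slightly unstable.

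Second, the wave grows over times of order $\nu^{-3/5}$. Its Reynolds stress drives new rolls, which modify the streak in a layer of size $\nu^{1/5}$. We choose the initial streak so that this modification is stabilizing. The amplitude of the wave then obeys
\beq\label{introA}
A'(s)=\Lambda_1A(s)+\Lambda_2A(s)\int_0^\infty\sigma^{3/2}|A(s-\sigma)|^2\,d\sigma,\qquad \Re\Lambda_2<0<\Re\Lambda_1,
\eeq
so that the wave grows and then dies out.

Third, the new rolls, which have size $\nu$, survive the wave. They create a streak of order one.

\medskip

The method comes from the work of Bian and Grenier \cite{BG} on Prandtl's layers, which builds on \cite{Gr}. There, a first stage of the evolution creates a thin layer which becomes unstable in its turn. The slowly varying background is frozen, the linearized operator is inverted at and away from its eigenvalue, and the secondary instability is expanded until the error is $O(\nu^N)$. In \cite{BG} the construction stops while the secondary wave is growing. Here we follow the wave through its whole life and keep the mean flow that it produces.

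The size $\nu^{1/2}$ of the first streak is Chapman's. The loop between rolls, streaks and waves is that of the vortex--wave interaction theory of Hall and Smith \cite{HS} and of Waleffe's self-sustaining process \cite{Wal1}. Amplitude equations with memory are known in formal critical layer theory, see \cite{GC}.

\medskip

Section 2 contains the linear analysis: the equations of the centre layer, the choice of the neutral mode, and the inversion of the operators which govern waves and mean flows. The secondary instability is constructed in Section 3, and Theorem \ref{main} is proved in Section 4.

\subsubsection*{Notations}

All vector fields are $2\pi/\beta$ periodic in $z$, for an integer $\beta$ chosen in Proposition \ref{neutral}. They are invariant under the reflections $y\to-y$ and $z\to-z$: the component normal to the mirror is odd and the other two are even. Equations for velocities are understood modulo gradients.

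We set $Q(u,u')=(u\cdot\nabla)u'$. The average of $f$ in $x$ is $(f)_0$, and $(f)_{\ne}=f-(f)_0$. We write $\|\cdot\|$ for the $L^2$ norm in the vertical variable, and $\jY=(1+Y^2)^{1/2}$.

A small constant $\mu>0$ will be fixed in Section \ref{last}. We define
\beq\label{param}
\begin{gathered}
\ell=\nu^{1/4},\qquad \eta=(\mu\ell)^{2/5},\qquad T=\eta^{-1}\ell^{-2},\qquad d=(\nu T)^{1/2}=\ell\eta^{-1/2},\\
M=\mu\nu,\qquad B=\eta^{7/4}\ell^{7/2},\qquad \rho=(y^2+\ell^2)^{1/2},\qquad\rho_d=|y|+d .
\end{gathered}
\eeq
Thus $\eta\sim\nu^{1/10}$, $T\sim\nu^{-3/5}$ and $d\sim\nu^{1/5}$. We will use the identities
\beq\label{ident}
MTd=\eta\ell^2,\qquad MT=\eta^{3/2}\ell,\qquad B^2T=M\ell^2 .
\eeq

\section{Preliminaries}

\subsection{Orr Sommerfeld equations in the centre layer}

Near $y=0$ we will meet flows of the form $(c-y^2+\ell^2F(z),0,0)$, with $F$ real, smooth and even. Let $Y=y/\ell$. For a perturbation $(u,\ell v,w)e^{in(x-ct)}$, $n\ge1$, with pressure $\ell^2P(z)e^{in(x-ct)}$, the leading part of the linearized equations is
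\beq\label{inner}
\left\{\begin{aligned}
&Du-2Yv+F'w+inP=r_1,\\
&Dw+P'=r_3,\\
&inu+\partial_Yv+\partial_zw=0,
\end{aligned}\right.
\eeq
where $Y\in\R$, $r=(r_1,r_3)$ is a source, and
$$
D=\lambda-\partial_Y^2-inY^2,\qquad \lambda=inF(z).
$$
The link with the Navier Stokes equations is made in Section \ref{secinv}. We first treat $\lambda$ as a parameter. Let
$$
\sV=\{f:\ \jY f,\ f'\in L^2(\R)\},\qquad \sZ=\{v\hbox{ odd}:\ v\in L^2(\R),\ v'\in\sV\}.
$$

\begin{lemma}\label{model}
For $\lambda$ in a neighbourhood of $\{\Re\lambda\ge0\}$, $D$ is an isomorphism from $\sV$ onto its dual $\sV'$. For every even $r\in\sV'$ there is a unique pair $(v,\Pi(r))\in\sZ\times\C$ such that
\beq\label{OS}
Dv'+2inYv=r-\Pi(r).
\eeq
These solutions are holomorphic in $\lambda$. If $\lambda$ stays near a compact subset of $i\R$, there exists $\theta\in(0,1/2)$ such that the maps $r\mapsto\jY^\theta D^{-1}r\in\sV$ and $r\mapsto\jY^\theta v\in\sZ$ are bounded on $\sY=\jY^{1-\theta}L^2$, and holomorphic in $\lambda$.
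\end{lemma}

Note that constants belong to $\sY$, and that $\Pi(1)=1$.

\begin{proof}
For $\lambda=0$ the form $\|f'\|^2-in\|Yf\|^2$ is coercive on $\sV$. Since $\sV$ is compactly embedded in $L^2$, $D$ is Fredholm of index $0$ for all $\lambda$. The real part of its form shows that it is injective when $\Re\lambda\ge0$.

By Hardy's inequality, the derivatives of the elements of $\sZ$ are the even elements of $\sV$ with zero integral. Hence \eqref{OS} is equivalent to $a(v,\phi)=\langle r,\phi'\rangle$ for all $\phi\in\sZ$, where
$$
a(v,\phi)=\int v''\bar\phi''+(\lambda-inY^2)v'\bar\phi'+2inYv\bar\phi' .
$$
As $2\Re\int Yv\bar v'=-\|v\|^2$, we have, for $\lambda=0$,
\beq\label{coer}
\Re a(v,v)-2\Im a(v,v)\ge\|v''\|^2+n\|Yv'\|^2+n\|v\|^2 .
\eeq
The problem is therefore again Fredholm of index $0$.

Assume that $r=0$ and $\Re\lambda\ge0$. Differentiating \eqref{OS} gives $Dv''=-2inv$. Testing against $\chi(Y/R)^2\bar v''$, where $\chi$ is a cutoff, and letting $R\to\infty$, we obtain $v''\in\sV$. Now $\langle Dv'',v''\rangle=2in\|v'\|^2$ is purely imaginary. Hence $v'''=0$ and $v=0$.

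Finally, replacing $(v,\phi)$ by $(\jY^{-\theta}v,\jY^\theta\phi)$ changes $a$ by $O(\theta)\|v\|_\sZ\|\phi\|_\sZ$, and similarly for the form of $D$ on $\sV$. The conjugated forms remain invertible for small $\theta$, which gives the last assertion.
\end{proof}

We now reduce \eqref{inner} to a scalar equation. We look for solutions which are smooth in $z$, with $u,w\in\sV$ and $v\in\sZ$. The second and third equations give
$$
w=D^{-1}(r_3-P'),\qquad u=in^{-1}(\partial_Yv+\partial_zw).
$$
Adding $in$ times the first equation to the $z$ derivative of the second one, we see that the first one is equivalent to
$$
D\partial_Yv+2inYv=P''-n^2P+\tilde r,\qquad \tilde r=2inF'w-inr_1-\partial_zr_3 .
$$
By Lemma \ref{model}, this determines $v$, and it requires $P''-n^2P+\Pi(\tilde r)=0$. For $n=1$ we define
$$
R(\lambda)=\Pi(D^{-1}1),\qquad I(\lambda)=\exp\Bigl(-2\int_0^\lambda R\Bigr),\qquad J(\omega)=I(i\omega).
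$$
A rescaling of $Y$ shows that, for general $n$, $\Pi(D^{-1}1)=n^{-1/2}R(n^{-1/2}\lambda)$. Setting $J_n(z)=J(\sqrt n\,F(z))$, we conclude that \eqref{inner} is equivalent to
\beq\label{scalar}
(J_nP')'-n^2J_nP=J_n\,h[r],\qquad h[r]=\Pi\bigl(inr_1+\partial_zr_3-2inF'D^{-1}r_3\bigr).
\eeq
The function $J$ is real analytic on $\R$ and never vanishes. It can be computed explicitly.

\begin{lemma}\label{lemJ}
There exists $C>0$ such that
\beq\label{asJ}
J(\omega)\sim Ce^{-9i\pi/8}\omega^{-3/2}\quad(\omega\to+\infty),\qquad J(\omega)\sim Ce^{3i\pi/8}|\omega|^{-3/2}\quad(\omega\to-\infty),
\eeq
and these relations may be differentiated. There is a compact interval $\cI\subset(0,\infty)$ on which $\arg J$ varies by more than $\pi$, and in the interior of which the line $\R J''(\omega)$, extended by continuity through the zeros of $J''$, takes every direction.
\end{lemma}

\begin{proof}
Let $n=1$, $\kappa=e^{-i\pi/4}$ and $H=-\partial_Y^2+\kappa^2Y^2$, so that $D=\lambda+H$. Let $\mathsf s(t)=\sinh2\kappa t$, $\mathsf c(t)=\cosh2\kappa t$ and
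$$
g_t=\mathsf c(t)^{-1/2}\exp\Bigl(-{\kappa\,\mathsf s(t)\over2\mathsf c(t)}Y^2\Bigr),\qquad \phi_t=\mathsf s(t)g_t .
$$
The real part of $\kappa\mathsf s/\mathsf c$ is positive for $t>0$, and of order $t^3$ near $0$. Thus $\|\phi_t\|_{L^1}=O(t^{-1/2})$ and $\|\phi_t\|=O(t^{1/4})$ as $t\to0$. Direct computations give
$$
\partial_tg_t+Hg_t=0,\qquad \partial_t\phi_t'+H\phi_t'+4\kappa^2Y\phi_t=0 .
$$

Let $\Re\lambda$ be large. Then $D^{-1}1=\int_0^\infty e^{-\lambda t}g_t\,dt$, since both sides are bounded solutions of $Dg=1$, which are unique by the maximum principle for $|g|$. For $v\in\sZ$, the equation on $\phi_t$ gives
$$
\int\phi_t\,(Dv'+2iYv)\,dY=\int v\,(\partial_t-\lambda)\phi_t'\,dY .
$$
We multiply by $e^{-\lambda t}$ and integrate in $t$. The right hand side gives $0$, so that
$$
\int_0^\infty e^{-\lambda t}\int\phi_t\,\bigl(D^{-1}1-R(\lambda)\bigr)\,dY\,dt=0 .
$$
As $\int g_tg_{t'}\,dY=(2\pi/\kappa)^{1/2}\mathsf s(t+t')^{-1/2}$, this reads
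$$
R(\lambda)\int_0^\infty e^{-\lambda t}\mathsf s^{1/2}dt={1\over2\kappa}\int_0^\infty e^{-\lambda t}(\mathsf c-1)\mathsf s^{-1/2}dt
={1\over2\kappa}\int_0^\infty e^{-\lambda t}\Bigl({\lambda\over\kappa}\mathsf s^{1/2}-\mathsf s^{-1/2}\Bigr)dt .
$$
These are Beta integrals in the variable $e^{-4\kappa t}$, first for $\kappa>0$ and then by analytic continuation. With $m=\lambda/4\kappa$ we find
\beq\label{formR}
R(\lambda)={2\over\kappa}\Bigl[m-\Bigl(m^2-{1\over16}\Bigr){\Gamma(m+1/4)^2\over\Gamma(m+3/4)^2}\Bigr].
\eeq
By analyticity this holds for $\Re\lambda\ge0$.

By Stirling's formula the bracket equals $3/(32m)+O(m^{-3})$ for $|\arg m|\le7\pi/8$. Hence $\log I$ is a holomorphic function of $m$ in this sector, real for $m>0$, and equal to $-{3\over2}\log m+\hbox{const}+o(1)$ at infinity. Since $\lambda=i\omega$ corresponds to $m=e^{3i\pi/4}\omega/4$, this gives \eqref{asJ}. It also shows that the continuous argument of $J$ goes from $0$ to $-9\pi/8$ on $[0,\infty)$.

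The function $d^2I/dm^2$ is real for $m>0$ and behaves like a multiple of $m^{-7/2}$. We apply the argument principle to it in the sector $0\le\arg m\le3\pi/4$, with small indentations around the zeros which lie on the boundary. The real axis contributes $0$, the indentations contribute negatively, and the large arc contributes $-21\pi/8+o(1)$. The total is nonnegative. Hence along the ray $\arg m=3\pi/4$ the line $\R J''$ turns by at least $21\pi/8>\pi$. Any sufficiently large $\cI$ is then suitable.
\end{proof}

\subsection{A neutral mode with a stabilizing feedback}

Assume that \eqref{scalar}, with $n=1$, $F=F_*$ and $r=0$, has an even periodic solution $P_*\ne0$. Let $\Phi_*=(u_*,v_*,w_*)$ be the corresponding solution of \eqref{inner}. We define
\beq\label{defb}
\Sigma(z)=\int_\R|w_*|^2\,dY,\qquad b[f]=\int_\T J'(F_*)\,(P_*'^2+P_*^2)\,f\,dz,\qquad\Lambda[f]=-i\,{b[f]\over b[1]} .
\eeq
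We will see that $\Re\Lambda[f]$ is the growth rate created by a change $f$ of $F_*$, and that the wave changes $F_*$ in the direction $\Sigma''$.

\begin{proposition}\label{neutral}
There exist an integer $\beta$ and real even trigonometric polynomials $F_*$ and $f_1$ in $\beta z$ such that, for $F=F_*$ and $r=0$, equation \eqref{scalar} has a nonzero even $2\pi/\beta$ periodic solution if $n=1$, and has none if $n\ge2$. Moreover
\beq\label{signs}
b[1]\ne0,\qquad \Re\Lambda[f_1]=1,\qquad\Re\Lambda[\Sigma'']<0 .
\eeq
\end{proposition}

\begin{proof}
\emph{Step 1: the long wave limit.} Let $\zeta=\beta z$ and $e=\beta^{-2}$. In this proof $F$ is an even $2\pi$ periodic function of $\zeta$, and integrals are over $(0,\pi)$. The equation is $(J_nP_\zeta)_\zeta=n^2eJ_nP$. Let $P$ be its solution with $P(0)=1$ and $P_\zeta(0)=0$. Then $J_nP_\zeta=n^2e\int_0^\zeta J_nP$. For $e>0$, a nonzero even periodic solution therefore exists if and only if
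$$
\Delta_n(F,e):=\int J_nP\,d\zeta=0 .
$$
The function $\Delta_n$ is smooth on $C^0\times\R$, and $\Delta_n(F,0)=\int J(\sqrt nF)$.

Fix a compact neighbourhood $\cI'\subset(0,\infty)$ of $\cI$. By \eqref{asJ} there exists $n_0$ such that $\Re(e^{9i\pi/8}J_n)>0$ whenever $n\ge n_0$ and $F$ has values in $\cI'$. Multiplying the equation by $\bar P$, we see that it has no nonzero periodic solution for these $n$, whatever $e>0$.

Let
$$
\sn(\omega)={\|(i\omega+H)^{-1}1\|^2\over|J(\omega)|^2},\qquad\Xi(\zeta)=\int_0^\zeta J(F).
$$
As $e\to0$ we have $P\to1$, $\beta P_\zeta\to0$, and $e^{-1}\Sigma\to|\Xi|^2\sn(F)$ in $C^2$. We claim that it suffices to find a smooth $F$, with values in the interior of $\cI'$, such that
\beq\label{cond1}
\int J(F)=0,\qquad b:=\int J'(F)\ne0,\qquad\int J(\sqrt nF)\ne0\quad(2\le n<n_0),
\eeq
and such that, with $\sa=\Im(J'/b)$,
\beq\label{cond2}
\int\sa(F)\,\bigl(|\Xi|^2\sn(F)\bigr)_{\zeta\zeta}\,d\zeta<0 .
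\eeq
Indeed $\sa(F)$ is then not identically zero, so $\int\sa(F)f_1\ne0$ for some even trigonometric polynomial $f_1$. This means that $(p_1,p_2)\mapsto\Delta_1(F+p_1+p_2f_1,0)$ is a local diffeomorphism from $\R^2$ to $\C$. We replace $F$ by a trigonometric polynomial which is close to it in $C^2$, we take $\beta$ large, and we restore $\Delta_1=0$ by adding a small $p_1+p_2f_1$. All the other conditions are open. Since $\Re\Lambda[f]=\Im(b[f]/b[1])$, we get \eqref{signs} after multiplying $f_1$ by a constant.

\medskip

\emph{Step 2: the distribution of the values of $F$.} Let $F^\flat(\vartheta)$ be the increasing affine function of $\cos\vartheta$ whose range is $\cI$. Let $\varpi$ be a smooth, even, positive, periodic function with mean $1$. The change of variables $d\zeta=\varpi\,d\vartheta$ turns $F^\flat$ into a smooth even function $F_0(\zeta)$. The three integrals in \eqref{cond1} are then linear in $\varpi$, and the normalization of $\varpi$ plays no role.

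The values of $\int J(F^\flat)\varpi$ form a convex set. If this set did not contain $0$, then $J(\cI)$ would lie in a closed half plane bounded by a line through $0$, contrary to Lemma \ref{lemJ}. Hence the positive $\varpi$ form a nonempty open subset of the real vector space $\mathcal P=\{\varpi:\int J(F^\flat)\varpi=0\}$.

The map $\varpi\mapsto b$ sends $\mathcal P$ onto $\C$. Otherwise we would have $\Re(\alpha_1J'+\alpha_0J)=0$ on $\cI$, hence on $\R$, with $\alpha_1\ne0$. The two constants in \eqref{asJ} are independent over $\R$, so this gives first $\alpha_0=0$ and then $\alpha_1=0$.

Similarly, $\int J(\sqrt nF^\flat)\varpi$ does not vanish identically on $\mathcal P$ if $n\ge2$. Otherwise $J(\sqrt n\,\omega)=\alpha_0J(\omega)+\alpha_1\overline{J(\omega)}$ on $\R$. Then \eqref{asJ} gives $\alpha_1=0$ and $\alpha_0=n^{-3/4}$, which is impossible at $\omega=0$.

The function $\sn$ is real analytic and is not constant. Indeed, testing $(i\omega+H)g=1$ against a fixed function gives $\|g\|\ge c/|\omega|$ for large $|\omega|$, so that $\sn$ is unbounded. Thus $J''\sn'$ has finitely many zeros in $\cI$.

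By Lemma \ref{lemJ}, for every $b$ outside finitely many lines, there is $\omega_0$ in the interior of $\cI$ such that $J''(\omega_0)/b$ is real and nonzero and $\sn'(\omega_0)\ne0$. A small rotation of $b$ in the proper direction then gives
\beq\label{good}
\sa'(\omega_0)\,\sn'(\omega_0)>0 .
\eeq
The attainable values of $b$ form an open set, and \eqref{good} is an open condition. We can therefore choose $\varpi$ such that $F_0$ satisfies both \eqref{cond1} and \eqref{good}.

\medskip

\emph{Step 3: the sign of the feedback.} The zeros of $\Xi$ are isolated, since $J\ne0$. We can thus choose a smooth even periodic $\chi\not\equiv0$ on the support of which $\Xi\ne0$ and $(\sa'\sn')(F_0)>0$. As $\sa(F_0)\not\equiv0$, we may pick $f_1$ as in Step 1. For large integers $j$ let
$$
F_j=F_0+j^{-1/2}\chi\cos j\zeta+p_{1,j}+p_{2,j}f_1,
$$
where $p_{1,j},p_{2,j}\to0$ are such that $\int J(F_j)=0$. Then $F_j\to F_0$ uniformly, so \eqref{cond1} holds for large $j$, and $F_j'=-j^{1/2}\chi\sin j\zeta+O(1)$. After one integration by parts, the integral \eqref{cond2} for $F_j$ equals
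$$
-{j\over2}\int\chi^2\,|\Xi|^2\,(\sa'\sn')(F_0)\,d\zeta+o(j),
$$
which is negative for large $j$.
\end{proof}

From now on $F=F_*$ in \eqref{inner}. For $n=1$ and a smooth even function $f(z)$, we set $\mathsf k[f]\Phi_*=(ifu_*+f'w_*,\ ifw_*)$.

\begin{lemma}\label{solv}
Let $r$ be smooth in $z$ with values in $\sY$. If $n\ge2$, \eqref{inner} has a solution. If $n=1$, it has a solution if and only if
$$
\mathfrak b(r):=-\int_\T J_1\,h[r]\,P_*\,dz=0 .
$$
The solution can be chosen linear in $r$ and smooth in $z$, with $\jY^\theta(u,w)\in\sV$ and $\jY^\theta v\in\sZ$, and it is estimated with a finite loss of $z$ derivatives. Moreover $\mathfrak b(\mathsf k[f]\Phi_*)=b[f]$.
\end{lemma}

\begin{proof}
The left hand side of \eqref{scalar} is a symmetric Fredholm operator on even functions. Its kernel is $\{0\}$ or $\C P_*$, since an even solution is determined by $P(0)$. Together with Lemma \ref{model}, this gives all but the last assertion.

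Let $f$ be real and $F=F_*+tf$. We construct $(u,v,w)$ from the fixed pressure $P_*$, as in the reduction above with $r=0$. This field solves \eqref{inner} with $r_3=0$ and with a source $r_1$ independent of $Y$, given by $iJ_1r_1=(J_1P_*')'-J_1P_*$. We differentiate at $t=0$ and apply $\mathfrak b$, which vanishes on the range of \eqref{inner}. We get
$$
\mathfrak b(\mathsf k[f]\Phi_*)=-{d\over dt}\int P_*\bigl[(J_1P_*')'-J_1P_*\bigr]dz=b[f].
$$
Complex $f$ follow by linearity.
\end{proof}

We fix a source $r_*=(r_{*,1}(z),0)$, independent of $Y$, with $\mathfrak b(r_*)=1$.

\subsection{Functional spaces}

The instability will evolve in a slow time $s\in\R$. We write $f\prec g$ if, for all $\eps>0$ and all $i,j\ge0$, there exists $C$ such that, for small $\nu$,
$$
|\partial_s^i\partial_z^jf|\le C\,(\nu^{-1}e^{|s|})^\eps\,g .
$$
The notation $\|f\|\prec g$ has the same meaning, with the $L^2_y$ norm in place of the modulus. Powers of $\log\nu^{-1}$ and of $|s|$ are invisible in this notation. Let $e_-(s)=\min(1,e^s)$, and let $c$ be a real constant, fixed in Section \ref{secstreak}.

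\begin{definition}
For $n\ge1$, $\cX_n$ is the set of fields $u(y,z)$ which vanish at $y=\pm1$, such that $e^{inx}u$ is divergence free and
$$
\|\rho u\|+\ell^2\|\partial_yu\|\prec1 .
$$
$\cY_n$ is the set of sources $\rho g^a+\ell^2\partial_yg^b$ with $\|g^a\|+\|g^b\|\prec1$.

The spaces $\cX$ and $\cY$ consist of the finite sums $\sum_{n\ge1}e^{in(x-ct)}u_n(s,y,z)+\hbox{\rm c.c.}$, where the $u_n$ satisfy the same conditions with $\prec e^{-|s|}$ instead of $\prec1$.

$\cM$ is the set of real divergence free fields $\bar u(s,y,z)$, smooth in $(s,z)$ with values in $H^1_0(-1,1)$, such that
$$
\bar u_1,\ d\,\partial_y\bar u_1\prec T\rho_d\,e_-,\qquad \bar u_2\prec e_-,\qquad \bar u_3\prec\rho_d^{-1}e_- .
$$
$\cG$ is the set of real sources $G(s,y,z)$ of the form
$$
G_1=G_1^a+d\,\partial_yG_1^b,\qquad G_i=G_i^a+\ell\,\partial_yG_i^b\quad(i=2,3),
$$
with $G_1^a,G_1^b\prec T\rho_de_-$, and $G_i^a,G_i^b\prec\rho^{-1}e_-$ for $i=2,3$.
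\end{definition}

Let $u\in\cX_n$. The divergence free condition gives $\|\rho\,\partial_yu_2\|\prec1$, and $\|u_2\|\le2\|y\partial_yu_2\|$ by Hardy's inequality. Using Sobolev's inequality on intervals of length comparable to $\rho$, we obtain
\beq\label{bounds}
\|u_2\|\prec1,\qquad u\prec\ell^{-1}\rho^{-1/2},\qquad u_2\prec\rho^{-1/2}.
\eeq
For a function $f(s,z)$ and for $\bar u\in\cM$ we define
$$
K[f]u=\ell^2\bigl(f\,\partial_xu+\partial_zf\,u_3\,e_1\bigr),\qquad\tr\bar u={\bar u_1(s,0,z)\over Td},
$$
where $\partial_x=in$ on $\cX_n$. Then $\tr\bar u\prec e_-$, and $K[f]$ maps $\cX$ to $\cY$ if $f\prec1$.

\begin{lemma}\label{prod}
Let $u,u'\in\cX$ and $\bar u,\bar u'\in\cM$. Then
\begin{gather}
Q(u,u')_{\ne}\in\ell^{-7/2}\cY,\qquad \ell^2Q(u,u')_0\in\cG,\qquad Q(\bar u,\bar u')\in\ell^{-1}\cG,\label{p1}\\
M\bigl(Q(\bar u,u)+Q(u,\bar u)\bigr)-\eta K[\tr\bar u]u\in\eta^{3/2}\cY .\label{p2}
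\end{gather}
\end{lemma}

\begin{proof}
We omit the weights in $s$. For \eqref{p1} we write $Q$ in divergence form. By \eqref{bounds},
$$
\|\rho^{-1}u\otimes u'\|+\ell^{-2}\|u_2u'\|\prec\ell^{-7/2},\qquad \ell^2u\otimes u'\prec\rho^{-1},\qquad \ell^2u_2u'\prec\ell\rho^{-1}.
$$
As $\rho^{-1}\le Td$, this gives the first two assertions. For the third one, we have $\bar u_2\bar u'_i\prec\rho_d^{-1}$ and $\bar u_3\bar u_i'\prec d^{-1}\rho_d^{-1}$ if $i=2,3$. We also have $\bar u_2\bar u_1'\prec T\rho_d$ and $\bar u_3\bar u_1'\prec d^{-1}T\rho_d$.

By \eqref{ident}, $\eta K[\tr\bar u]u$ is the contribution of $\bar u_1(s,0,z)$ to the quadratic term of \eqref{p2}. Since $\rho_d/\rho\le2d/\ell$,
$$
\bar u_1-\bar u_1|_{y=0}\prec T\ell^{-1}\rho^2,\qquad \partial_y\bar u_1\prec T\ell^{-1}\rho .
$$
As $\|\rho u\|+\|u_2\|\prec1$, the rest of $\bar u_1$ contributes an element of $MT\ell^{-1}\cY=\eta^{3/2}\cY$. The terms $\bar u_2\partial_yu$, $\bar u_3\partial_zu$ and $\dv(u\otimes(0,\bar u_2,\bar u_3))$ belong to $\ell^{-3}\cY$, and $\ell^{-3}\le T\ell^{-1}$.
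\end{proof}

\subsection{Inverse of the linearized operator}\label{secinv}

On $\cX_n$ we define
$$
L_0u=-iny^2u-2yu_2e_1-\nu\Delta u,\qquad L_*=L_0+K[F_*],
$$
where $\Delta=\partial_y^2+\partial_z^2-n^2$. All the solution operators of this section are linear and lose finitely many $z$ derivatives. They may therefore be applied with $s$ as a parameter.

\begin{lemma}\label{L0}
For every $g\in\cY_n$ there exists $u\in\cX_n$ with $L_0u=g$.
\end{lemma}

\begin{proof}
Consider a Fourier mode $e^{i\xi z}$, and let $k^2=n^2+\xi^2$. We test the equation against $(in\phi'/k^2,\phi,i\xi\phi'/k^2)$, with $\phi\in H_0^2(-1,1)$. For $v=u_2$ this gives the Orr Sommerfeld form
$$
\nu\int(v''-k^2v)(\bar\phi''-k^2\bar\phi)-in\int y^2(v'\bar\phi'+k^2v\bar\phi)+2in\int yv\bar\phi' .
$$
As in \eqref{coer}, for $\phi=v$ its real part minus twice its imaginary part is at least $\nu\|v''\|^2+\|yv'\|^2+\|v\|^2$. Moreover
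$$
\ell^2\|f\|^2\le\|yf\|^2+\nu\|f'\|^2\qquad\hbox{for }f\in H^1_0 .
$$
The Lax Milgram theorem thus provides $v$, with $\|v\|+\|\rho v'\|+\ell^2\|v''\|\le Ck^2(\|g^a\|+\|g^b\|)$.

The normal vorticity $\omega=i\xi u_1-inu_3$ must solve
$$
(-iny^2-\nu\Delta)\omega=2i\xi yv+i\xi g_1-ing_3,\qquad \omega(\pm1)=0 .
$$
This problem is coercive for the norm $\|\rho\omega\|+\ell^2\|\omega'\|$. We recover $u_1$ and $u_3$ from $v'$ and $\omega$. All the bounds are polynomial in $k$.
\end{proof}

Let $\chi_0(y)$ be an even cutoff, equal to $1$ for $|y|\le1/4$ and to $0$ for $|y|\ge1/2$. To a solution of \eqref{inner} given by Lemma \ref{solv} we associate the field
$$
\mathcal T(u,v,w)=\ell^{-3/2}\bigl(\chi_0u+in^{-1}\ell\chi_0'v,\ \ell\chi_0v,\ \chi_0w\bigr)\big|_{Y=y/\ell}\ \in\cX_n .
$$
We claim that, modulo the gradient of $\ell^{1/2}P(z)e^{inx}$,
\beq\label{transfer}
L_*\mathcal T(u,v,w)-\ell^{1/2}(r_1,0,r_3)|_{Y=y/\ell}\in\ell^\theta\cY_n .
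\eeq
Indeed there are three kinds of errors.
\begin{itemize}
\item Those due to $\chi_0$ are supported in $|y|\ge1/4$. There the weights $\jY^\theta$ give a factor $\ell^\theta$, and the pressure is $O(\ell^{1/2})$.
\item The horizontal viscous terms belong to $\ell^2\cY_n$.
\item The second component of $L_*\mathcal T$ involves only $v_\ell=\ell^{-1/2}\chi_0v$. It belongs to $\ell^\theta\cY_n$, because $\|\rho v_\ell\|\prec\ell^\theta$ and $\ell^2\|\partial_yv_\ell\|\prec\ell$.
\end{itemize}

From now on $\theta$ denotes the exponent associated with $n=1$. We set
$$
\Phi=\mathcal T\Phi_*,\qquad g_*=\ell^{1/2}r_{*,1}(z)e_1\in\cY_1 .
$$

\begin{proposition}\label{frozen}
We have $L_*\Phi\in\ell^\theta\cY_1$. For every smooth even $f(z)$ there exists $\Psi[f]\in\cX_1$ such that
\beq\label{Psi}
L_*\Psi[f]-K[f]\Phi+b[f]g_*\in\ell^\theta\cY_1 .
\eeq
For every $g\in\cY_n$ there exist $u\in\cX_n$ and a number $h\prec1$, with $h=0$ if $n\ge2$, such that
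\beq\label{gen}
L_*u-g+hg_*\in\ell^\theta\cY_n .
\eeq
\end{proposition}

\begin{proof}
The first assertion is \eqref{transfer} with $r=0$. For the second one, we apply Lemma \ref{solv} and \eqref{transfer} to $r=\mathsf k[f]\Phi_*-b[f]r_*$. The second component of $K[f]\Phi$ lies in $\ell\cY_1$ by \eqref{bounds}.

For the third one, let $u^1$ solve $L_0u^1=g$. The second component of $K[F_*]u^1$ lies in $\ell\cY_n$. Its other components, extended by zero, are of the form $\ell^{1/2}r(y/\ell,z)$ with $\|r\|_{L^2_Y}\prec1$. We solve \eqref{inner} with source $-r-hr_*$, where $h=-\mathfrak b(r)$ if $n=1$ and $h=0$ otherwise. We then add the image of this solution under $\mathcal T$ to $u^1$.

For $n\ge2$ the gain is a positive power of $\ell$ which depends on $n$. We repeat the procedure on the error until the gain is at least $\ell^\theta$.
\end{proof}

The error $\ell^\theta$ on $\Phi$ may be larger than the growth rate $\eta$. We reduce it by a small change of the streak.

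\begin{lemma}\label{tune}
There exist real numbers $p_1,p_2\prec\ell^\theta$ and $\Phi_\nu\in\Phi+\ell^\theta\cX_1$ such that, with $F_\nu=F_*+p_1+p_2f_1$,
$$
(L_0+K[F_\nu])\Phi_\nu\in\nu\cY_1 .
$$
\end{lemma}

\begin{proof}
We start from $(F_*,\Phi)$. Assume that the current error $g$ lies in $\ell^{j\theta}\cY_1$, with $j\ge1$. Let $u$ and $h$ be given by \eqref{gen} for the source $-g$. By \eqref{signs}, $b[1]$ and $b[f_1]$ are independent over $\R$. There is thus a real combination $f$ of $1$ and $f_1$ with $b[f]=h$.

We add $f$ to $F_\nu$, and $u-\Psi[f]$ to $\Phi_\nu$. By \eqref{Psi} and \eqref{gen}, the new error lies in $\ell^{(j+1)\theta}\cY_1$. Finitely many steps suffice.
\end{proof}

\subsection{Inverse of the mean flow operator}

For $x$ independent fields we define
$$
\cH=\partial_s-d^2\Delta,\qquad \cS\bar u=\cH\bar u-2Ty\,\bar u_2\,e_1 .
$$
All the evolution equations of this section are solved by Duhamel's formula from $s=-\infty$.

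\begin{lemma}\label{mean}
If $G\in\cG$, the solution $\bar u=\cS^{-1}G$ of $\cS\bar u=G$ belongs to $\cM$.
\end{lemma}

\begin{proof}
We omit the weight $e_-$, which is preserved by the time integrals. The Dirichlet heat kernel of $(-1,1)$ and its first derivative obey the usual Gaussian bounds. At time $d^2\sigma$, the average of $\rho^{-1}$ against such a Gaussian is at most $C\log\nu^{-1}/(\rho+d\sqrt\sigma)$. The average of $\rho_d$ is at most $C\rho_d(1+\sqrt\sigma)$. Moreover
$$
\int_0^1{\sigma^{-1/2}\,d\sigma\over\rho+d\sqrt\sigma}\prec\rho_d^{-1}.
$$
Hence the solution of the scalar Dirichlet problem $\cH W=G_3$ satisfies $W\prec\rho_d^{-1}$.

Let $\psi^1=\int_0^yW$. It satisfies $\psi^1\prec1$, and $\cH\psi^1$ is the odd primitive of $G_3$, which is $\prec1$. Let $\chi_1(y)$ be smooth and odd, with $\chi_1(1)=1$ and $\chi_1'(1)=0$. We set
$$
\psi=\psi^1-\chi_1(y)\,\psi^1|_{y=1},\qquad \bv^1=(-\partial_z\psi,\partial_y\psi).
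$$
This field is divergence free and vanishes on the walls. A primitive in $y$ of $G_2$ is $\prec1$, and we use it as a pressure. Then $\bv^2=(\bar u_2,\bar u_3)-\bv^1$ solves the Stokes system $\cH\bv^2+\nabla p=G'$ with $G'\prec1$.

The energy estimate gives $\|\bv^2\|\prec1$, a bound which includes $\partial_s\bv^2$. The $H^2$ estimate for the steady Stokes system then gives $\|\nabla p\|\prec1$, whence $\partial_zp\prec1$. The spanwise component of $\bv^2$ thus solves a scalar heat equation with a source $\prec1$, and is itself $\prec1$. Integrating the divergence free condition from $y=0$, we obtain
\beq\label{u2}
\bar u_3\prec\rho_d^{-1},\qquad \bar u_2+\partial_z\psi^1\prec|y|,\qquad \bar u_2\prec1 .
\eeq

Next, $\cH\bar u_1=2Ty\bar u_2+G_1$ gives $\bar u_1\prec T\rho_d$. Let $Z=d\partial_y\bar u_1+G_1^b$. By the equation, $d\partial_yZ\prec T\rho_d$. The averages of $Z$ over intervals of length $d$ are $\prec T\rho_d$ as well. Hence $Z\prec T\rho_d$, which ends the proof.
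\end{proof}

The Reynolds stress of the wave $\Phi e^{ix}+\hbox{c.c.}$, multiplied by $\ell^2$, and its divergence in $(y,z)$ are
$$
\cR=2\ell^2\Re(\Phi\otimes\bar\Phi),\qquad G_*=\dv\cR .
$$
From the definition of $\Phi$ and from \eqref{bounds},
\beq\label{stress}
\cR\prec\rho^{-1},\qquad \cR_{2i}\prec\ell\rho^{-1},\qquad\int_0^y\cR_{33}-\Sigma(z)\sgn y\prec\ell^2\rho^{-2}.
\eeq
For real $E(s)\prec e^{-2|s|}$ we define
$$
\cU[E]=-\cS^{-1}(EG_*)\in\cM,\qquad \cK E(s)={2\over\sqrt\pi}\int_0^\infty\sigma^{3/2}E(s-\sigma)\,d\sigma .
$$

\begin{lemma}\label{trace}
We have $\tr\cU[E]-\Sigma''\,\cK E\prec\eta^{1/2}e_-$.
\end{lemma}

\begin{proof}
We keep the notations of the previous proof, with $G=-EG_*$. By \eqref{stress}, $\psi^1$ solves
$$
\cH\psi^1=-E\,\bigl(\Sigma'\sgn y+\hbox{remainder}\bigr),\qquad\partial_y\psi^1(\pm1)=0,
$$
where the remainder is $\prec\ell\rho^{-1}$. We extend $\psi^1$ to $y\in\R$ by even reflections across the walls.

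Let $\sG_\sigma(Z)=(4\pi\sigma)^{-1/2}e^{-Z^2/4\sigma}$ and $\mathsf e_\sigma(Z)=\int_0^Z\sG_\sigma$. The remainder contributes $\prec\ell/d=\eta^{1/2}$ to $\psi^1$. The term $d^2\partial_z^2\psi^1$ and the reflected copies of $\sgn y$ contribute $\prec d$. With \eqref{u2} this gives
$$
\bar u_2-2\Sigma''\int_0^\infty E(s-\sigma)\,\mathsf e_\sigma(y/d)\,d\sigma\prec\eta^{1/2}+|y| .
$$

We insert this in Duhamel's formula for $\bar u_1(s,0,z)/Td$. The error terms above contribute $\prec\eta^{1/2}+d$. The term $d^2\partial_z^2\bar u_1$, and the replacement of the Dirichlet kernel by the free one, contribute $\prec d$. The source $G_1$ is of the same form as $G_3$, by \eqref{stress}, so it contributes $\prec(Td^2)^{-1}=\eta^2$. What remains is
$$
4\Sigma''\int_0^\infty E(s-\sigma)\int_0^\sigma\int_\R\sG_a(Z)\,Z\,\mathsf e_{\sigma-a}(Z)\,dZ\,da\,d\sigma .
$$
Since $Z\sG_a=-2a\sG_a'$, the integral in $Z$ equals $2a\,\sG_\sigma(0)=a/\sqrt{\pi\sigma}$. The whole expression is therefore $\Sigma''\cK E$.
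\end{proof}

\section{A self-extinguishing secondary instability}

\subsection{The first streak}\label{secstreak}

The solution of \eqref{NS1}--\eqref{NS2} with $f^\nu=0$ and $x$ independent data $U+\nu^{3/2}(0,\bv_0)$ is global, and is smooth for $t>0$. It is of the form
$$
u^0=\bigl(1-y^2+\ell^2\Theta,\ \nu^{3/2}\bv\bigr)(\tau,y,z),\qquad\tau=\nu t,
$$
where $\bv=(v_2,v_3)$ is divergence free and, with Dirichlet conditions,
\beq\label{streak}
\partial_\tau\bv-\Delta\bv+\nabla p=-\ell^2\bv\cdot\nabla\bv,\qquad\partial_\tau\Theta-\Delta\Theta-2yv_2=-\ell^2\bv\cdot\nabla\Theta .
\eeq

\begin{lemma}\label{control}
There exist $\tau_0\in(0,1)$ and a linear map $F\mapsto\bv_0$, from even trigonometric polynomials to smooth compactly supported divergence free fields, with the following property. The solution of \eqref{streak} without right hand sides, with data $(\bv_0,0)$, satisfies $\Theta(\tau_0,0,z)=F(z)-\langle F\rangle$, where $\langle F\rangle$ is the mean of $F$.
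\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(-1,1)$ be odd with $\phi'(0)=1$. For $\xi\ge1$ take $\bv_0=(\phi\cos\xi z,-\xi^{-1}\phi'\sin\xi z)$. Then $\Theta(\tau,0,z)=h_\xi(\tau)\cos\xi z$, and $h_\xi$ is analytic for $\tau>0$.

The generator of the linear system preserves smooth compactly supported fields, so $h_\xi$ is smooth up to $\tau=0$. Moreover
$$
\partial_\tau^2\Theta|_{\tau=0}=\Delta(2yv_2)+2y\Delta v_2,
$$
whence $h_\xi''(0)=4$. The zeros of the functions $h_\xi$ thus form a countable set, and we choose $\tau_0$ outside it.
\end{proof}

We apply this lemma to $F=F_\nu+\eta f_1$, and we set
$$
u_0^\nu=U+\nu^{3/2}(0,\bv_0),\qquad c=1-\ell^2\langle F\rangle,\qquad t=\nu^{-1}\tau_0+Ts .
$$
Then \eqref{th1} holds. By parabolic regularity, for $|\tau-\tau_0|\le\tau_0/2$ the solution of \eqref{streak} is bounded in every $C^m$, and it differs from the linear solution by $O(\ell^2)$.

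Note that $\tau=\tau_0+d^2s$. To work with $s\in\R$, we evaluate the coefficients $\Theta$ and $\bv$ at $\tau_0+\vartheta(d^2s)$, where $\vartheta$ is smooth, compactly supported, bounded by $\tau_0/2$, and equal to the identity near $0$. This changes nothing for $|s|=O(\log\nu^{-1})$. As $\Theta$ is even in $y$,
\beq\label{back}
u^0_1-c+y^2-\ell^2(F_\nu+\eta f_1)\prec d^2\rho^2,\qquad\partial_y(u_1^0+y^2)\prec\ell^2\rho .
\eeq

\subsection{Rewriting Navier Stokes equations}

We look for a solution of the form
$$
u=u^0+B\tilde u+M\bar u,\qquad\tilde u\in\cX,\quad\bar u\in\cM .
$$
Let $\cL=\partial_t+Q(u^0,\cdot)+Q(\cdot,u^0)-\nu\Delta$, and let
$$
\delta=\min(\theta/4,1/20).
$$
We divide the oscillating part of \eqref{NS1} by $B\eta$, and its $x$ average by $M/T$. Using \eqref{ident}, the unforced equation becomes $\cF(\tilde u,\bar u)=0$, where $\cF=\cF_0+\cF_1$ and
\beq\label{F0}
\cF_0(\tilde u,\bar u)=\Bigl(\eta^{-1}\cL\tilde u+K[\tr\bar u]\tilde u,\ \ \cS\bar u+\ell^2Q(\tilde u,\tilde u)_0\Bigr).
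\eeq
The remainder $\cF_1$ is a sum of linear and bilinear maps from $\cX\times\cM$ to $\nu^\delta(\cY\times\cG)$. Indeed, by Lemma \ref{prod}, it consists of the following terms:
\begin{itemize}
\item $B\eta^{-1}Q(\tilde u,\tilde u)_{\ne}\in\eta^{3/4}\cY$;
\item the remainder in \eqref{p2}, divided by $\eta$, which lies in $\eta^{1/2}\cY$;
\item $TMQ(\bar u,\bar u)\in\eta^{3/2}\cG$;
\item the interactions of $\bar u$ with the rolls $\nu^{3/2}\bv$, which are estimated in the same way and are smaller;
\item $T\ell^2(\bar u_2\partial_y\Theta+\bar u_3\partial_z\Theta)e_1\in\ell^2d^{-2}\cG=\eta\cG$.
\end{itemize}

By \eqref{back} and \eqref{bounds}, on each harmonic $u_n(s,y,z)$ of an element of $\cX$,
$$
\cL u_n=L_0u_n+K[F_\nu+\eta f_1]u_n+\eta\ell^2\partial_su_n\quad\hbox{modulo }d^2\cY .
$$
The rolls $\nu^{3/2}\bv$ only contribute $\ell^3\cY$ here. With Lemma \ref{tune} we deduce that, modulo $\nu^\delta\cY$, for every scalar function $a(s)\prec e^{-|s|}$,
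\beq\label{two}
\cL u_n=L_*u_n,\qquad\eta^{-1}\cL(a\Phi_\nu)=K[-ia'+af_1]\Phi .
\eeq

\subsection{The amplitude equation}

Let $\Lambda_1=\Lambda[f_1]$ and $\Lambda_2=\Lambda[\Sigma'']$. Recall that $\Re\Lambda_1=1$ and $\Re\Lambda_2<0$.

\begin{lemma}\label{amp}
There exists a nonzero solution $A\prec e^{-|s|}$, independent of $\nu$ and $\mu$, of
\beq\label{eqA}
A'=\Lambda_1A+\Lambda_2A\,\cK|A|^2 .
\eeq
For every $h\prec e^{-|s|}$ there exists a solution $a\prec e^{-|s|}$ of
\beq\label{eqa}
a'=\Lambda_1a+\Lambda_2\bigl(a\,\cK|A|^2+A\,\cK(2\Re\bar Aa)\bigr)+h .
\eeq
\end{lemma}

\begin{proof}
We solve
$$
A(s)=\exp\Bigl(\Lambda_1s+\Lambda_2\int_{-\infty}^s\cK|A|^2\Bigr)
$$
on $(-\infty,-s_0]$, for large $s_0$, by a contraction argument for $e^{-s}A$ in $L^\infty$. Since $\Re\Lambda_2<0$, we have $|A|\le e^s$, and the solution extends to $\R$. As $s\to+\infty$ we have $\cK|A|^2\ge c_0s^{3/2}$ for some $c_0>0$. Hence $A$ decays faster than any exponential.

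In \eqref{eqa} we set $a=A\alpha$ on $(-\infty,-s_0]$, and we solve
$$
\alpha(s)=\int_{-s_0}^s{h\over A}+2\Lambda_2\int_{-\infty}^s\cK(|A|^2\Re\alpha).
$$
The first term is $\prec1$. The second one is a contraction on bounded functions if $s_0$ is large, and it maps the first term to a bounded function. Thus $\alpha\prec1$.

For $s\ge-s_0$, \eqref{eqa} is a linear Volterra equation. The real part of $\Lambda_1+\Lambda_2\cK|A|^2$ is less than $-2$ for large $s$. The term $A\,\cK(2\Re\bar Aa)$ is bounded by $C(1+|s|)^{3/2}|A(s)|\sup_{s'\le s}|a(s')|$. Gronwall's lemma first bounds $a$, and Duhamel's formula then gives its decay. Derivatives are estimated by using the equations.
\end{proof}

\subsection{Construction of the instability}

\begin{theorem}\label{approx}
For every integer $j\ge1$ there exists $(\tilde u,\bar u)\in\cX\times\cM$ such that
$$
\cF(\tilde u,\bar u)\in\nu^{j\delta}(\cY\times\cG),\qquad\bar u-\cU[|A|^2]\in\nu^\delta\cM .
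$$
\end{theorem}

\begin{proof}
\emph{The leading term.} Let
$$
\varphi_0=-iA'+Af_1+\Sigma''A\,\cK|A|^2 .
$$
Equation \eqref{eqA} says that $b[\varphi_0]=0$ for all $s$. We define $Z_0=(\tilde u_0,\bar u_0)$ by
$$
\tilde u_0=\bigl(A\Phi_\nu-\eta\Psi[\varphi_0]\bigr)e^{i(x-ct)}+\hbox{c.c.},\qquad\bar u_0=\cU[|A|^2].
$$
By \eqref{two} and Lemma \ref{trace}, the first component of $\cF_0(Z_0)$ is, modulo $\nu^\delta\cY$, the wave with profile $K[\varphi_0]\Phi-L_*\Psi[\varphi_0]$. It lies in $\nu^\delta\cY$ by \eqref{Psi}. The second component lies in $\nu^\delta\cG$, by the definition of $\cU$ and by \eqref{p1}. This proves the case $j=1$.

\medskip

\emph{The linearized problem.} We claim that for every $(g,G)\in\cY\times\cG$ there exists $Z'=(\tilde u',\bar u')\in\cX\times\cM$ such that
\beq\label{lin}
D\cF_0(Z_0)Z'-(g,G)\in\nu^\delta(\cY\times\cG).
\eeq
Let $\bar u_G=\cS^{-1}G$. We apply \eqref{gen} to each harmonic of $g-K[\tr\bar u_G]\tilde u_0$. This gives profiles $u_n$ and a function $h(s)\prec e^{-|s|}$. For a scalar function $a(s)$ let
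$$
\varphi=-ia'+af_1+\Sigma''\bigl(a\,\cK|A|^2+A\,\cK(2\Re\bar Aa)\bigr).
$$
The equation $b[\varphi]=h$ is \eqref{eqa} with source $ih/b[1]$. We solve it by Lemma \ref{amp}, and we set
\begin{align*}
\tilde u'&=\bigl(a\Phi_\nu-\eta\Psi[\varphi]\bigr)e^{i(x-ct)}+\eta\sum_nu_ne^{in(x-ct)}+\hbox{c.c.},\\
\bar u'&=\bar u_G+\cU[2\Re\bar Aa].
\end{align*}

The first component of $D\cF_0(Z_0)Z'$ is
$$
\eta^{-1}\cL\tilde u'+K[\tr\bar u_0]\tilde u'+K[\tr\bar u']\tilde u_0 .
$$
We compute it modulo $\nu^\delta\cY$. By \eqref{two}, Lemma \ref{trace} and \eqref{Psi}, the terms which involve $a$ add up to the wave with profile $K[\varphi]\Phi-L_*\Psi[\varphi]=hg_*$. The $u_n$ give $g-K[\tr\bar u_G]\tilde u_0$, minus the wave with profile $hg_*$. The field $\bar u_G$ gives $K[\tr\bar u_G]\tilde u_0$. The sum is $g$.

In the second component, $\cS\bar u'=G-2\Re(\bar Aa)G_*$, while the quadratic terms equal $2\Re(\bar Aa)G_*$ modulo $\nu^\delta\cG$. This proves \eqref{lin}.

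\medskip

\emph{Iteration.} Assume that $Z-Z_0\in\nu^\delta(\cX\times\cM)$ and $\cF(Z)\in\nu^{j\delta}(\cY\times\cG)$, with $j\ge1$. Let $Z'\in\nu^{j\delta}(\cX\times\cM)$ be given by \eqref{lin} for the source $-\cF(Z)$. The quadratic part of $\cF_0$ maps $\cX\times\cM$ to $\cY\times\cG$, and $\cF_1$ gains a factor $\nu^\delta$. Hence $\cF(Z+Z')\in\nu^{(j+1)\delta}(\cY\times\cG)$.
\end{proof}

\section{Proof of the Theorem}

\subsection{From an approximate solution to an exact one}

Let $N\ge3$ and $k\ge2$. Let $N'$ be a large number, to be chosen below, and let $S=N'\log\nu^{-1}$. We apply Theorem \ref{approx} with $j\delta\ge N'$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $\chi_-$ be equal to $\chi$ on $(-\infty,0]$ and to $1$ on $[0,\infty)$. For $|s|\le3S$ we define
$$
u^{(0)}=u^0+B\chi(s/S)\,\tilde u+M\chi_-(s/S)\,\bar u .
$$
On this interval, the factor $(\nu^{-1}e^{|s|})^\eps$ in the definition of $\prec$ is an arbitrarily small negative power of $\nu$.

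We say that a function is $O(\nu^a)$ in $E^m$ if each of its derivatives in $(t,x,z)$ is $O(\nu^a)$ in $L^2_{x,z}H^m_y$, uniformly for $|s|\le3S$. Let $f^{(0)}$ be the force for which $u^{(0)}$ solves \eqref{NS1}. The cutoffs act only where the terms they multiply carry a weight smaller than $e^{-S}=\nu^{N'}$. Hence $f^{(0)}=O(\nu^{N'-C})$ in $E^{-1}$, modulo a gradient, where $C$ is an absolute constant.

The field $u^{(0)}$ and its derivatives in $(t,x,z)$ are bounded. The energy estimate for the steady Stokes system therefore gives $u^{(0)}=O(\nu^{-1})$ in $E^1$.

\medskip

It remains to gain regularity in $y$. At each time, let $u^{(m+1)}$ be the solution of the steady Stokes problem
$$
-\nu\Delta u^{(m+1)}+\nabla p=2\nu e_1-\partial_tu^{(m)}-Q(u^{(m)},u^{(m)}),
$$
together with \eqref{NS2}. The difference $w=u^{(m+1)}-u^{(m)}$ solves $-\nu\Delta w+\nabla p=-f^{(m)}$, and $u^{(m+1)}$ solves \eqref{NS1} with the force
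$$
f^{(m+1)}=\partial_tw+Q(u^{(m+1)},w)+Q(w,u^{(m)}).
$$
The product maps $E^{m+1}\times E^m$ to $E^m$ for $m\ge0$. By elliptic regularity and induction, there are constants $C_m$, independent of $N'$, such that
$$
u^{(m)}=O(\nu^{-C_m})\ \hbox{ in }E^{m+1},\qquad f^{(m)}=O(\nu^{N'-C_m})\ \hbox{ in }E^{m-1},
$$
and $u^{(m)}-u^{(0)}=O(\nu^{N'-C_m})$ in $E^1$. We choose $N'=N+C_{k+1}+1$.

The fields $u^{(k+1)}$ and $f^{(k+1)}$ are smooth up to the boundary. Indeed every term of the expansion is obtained by solving finitely many elliptic or parabolic problems in $y$ on $[-1,1]$, starting from smooth sources.

The procedure is local in time and commutes with translations in $x$. Hence $u^{(k+1)}=u^0$ and $f^{(k+1)}=0$ for $s\le-2S$, and both are independent of $x$ for $s\ge2S$.

\medskip

Let $f^\nu$ be $f^{(k+1)}$ multiplied by a smooth cutoff, with values in $[0,1]$, equal to $1$ for $s\le5S/2$ and to $0$ for $s\ge3S$. It satisfies \eqref{th2}, and its support in time has length at most $5ST$.

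We define $u^\nu=u^0$ for $s\le-2S$, and $u^\nu=u^{(k+1)}$ for $|s|\le2S$. For $s\ge2S$, $u^\nu$ is the $x$ independent solution with force $f^\nu$. It is global, since it solves the two dimensional Navier Stokes equations coupled to a linear advection diffusion equation.

\subsection{Growth of the second streak}\label{last}

Let $t_1$ be the time at which $s=2S$. We now set $\tau=\nu(t-t_1)$ and write $u^\nu=(1-y^2+\Theta,\ \nu\bv)$, so that
\begin{align}
\partial_\tau\bv-\Delta\bv+\dv(\bv\otimes\bv)+\nabla p&=\nu^{-2}(f_2^\nu,f_3^\nu),\label{roll}\\
\partial_\tau\Theta-\Delta\Theta+\dv(\bv\Theta)&=2yv_2+\nu^{-1}f_1^\nu .\label{theta}
\end{align}
In this section the constants do not depend on $\mu$, $N$ or $k$, and $o(1)$ refers to $\nu\to0$.

Let $\mathbb P$ be Leray's projection and $\mathbb A$ the Stokes operator in the $(y,z)$ variables. Let $X_q=L^q_yH^1_z$, and let $G_*^\perp$ denote the last two components of $G_*$. By Theorem \ref{approx},
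\beq\label{v0}
\bv(0)=-\mu\int_{-\infty}^{2S}|A(s)|^2\,e^{-d^2(2S-s)\mathbb A}\,\mathbb PG_*^\perp\,ds+o(1)_{X_1}.
\eeq
Moreover $\|G_*^\perp\|_{X_1}\le C$. Indeed $\Phi$ is the image under $\mathcal T$ of a fixed profile, so that
$$
\|\Phi\|_{X_2}+\|\partial_y\Phi_2\|_{X_2}\le C\ell^{-1},\qquad\|\Phi_2\|_{X_2}\le C,\qquad\|\partial_y\Phi\|_{X_2}\le C\ell^{-2},
$$
and the same bounds hold for its $z$ derivative.

\medskip

We first bound $\bv$, following Kato's method \cite{Kato}. The semigroup $e^{-\tau\mathbb A}\mathbb P$ commutes with $\partial_z$, and its gradient has norm at most $\tau^{-1/2}$ on $L^2$. We also have $\|g\|_{X_\infty}^2\le2\|g\|_{X_2}\|\partial_yg\|_{X_2}$ if $g$ vanishes on the walls. Hence the semigroup maps $X_2$ to $X_\infty$, and by duality $X_1$ to $X_2$, with norm at most $C\tau^{-1/4}$. Similarly $e^{-\tau\mathbb A}\mathbb P\dv$ maps $X_2$ to $X_2$ with norm at most $C\tau^{-1/2}$, and $X_2$ to $X_\infty$ with norm at most $C\tau^{-3/4}$.

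For $\tau\le1$ let
$$
\mathcal N(\tau)=\sup_{\tau'\le\tau}\Bigl(\tau'^{1/4}\|\bv(\tau')\|_{X_2}+\tau'^{1/2}\|\bv(\tau')\|_{X_\infty}\Bigr).
$$
As $H^1_z$ is an algebra, $\|\bv\otimes\bv\|_{X_2}\le C\tau^{-3/4}\mathcal N^2$. Duhamel's formula for \eqref{roll} and \eqref{v0} give $\mathcal N\le C\mu+C\mathcal N^2$ for small $\nu$. The function $\mathcal N$ is continuous and tends to $0$ as $\tau\to0$. If $\mu$ is small enough, we conclude that for $0<\tau\le1$,
\beq\label{kato}
\|\bv(\tau)\|_{L^2}\le C\mu\tau^{-1/4},\qquad\|\bv(\tau)-e^{-\tau\mathbb A}\bv(0)\|_{L^2}\le C\mu^2\tau^{-1/4}.
\eeq

\medskip

We now choose a test function. By \eqref{signs}, $\Sigma$ is not constant, so it has a nonzero Fourier coefficient of index $\xi\ge1$. For $\phi=\phi_0(y)\cos\xi z$, with $\phi_0\in C_c^\infty(-1,1)$ even, let
$$
\mathbf e=\int_0^1e^{-\tau\mathbb A}\,\mathbb P(2y\phi,0)\,d\tau=\mathbb A^{-1}(1-e^{-\mathbb A})\,\mathbb P(2y\phi,0).
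$$
A symmetric divergence free field of spanwise frequency $\xi$ which is orthogonal to all the $(2y\phi,0)$ has zero vertical component, and therefore vanishes. The fields $\mathbf e$ are thus dense in the part of the domain of $\mathbb A$ made of symmetric fields of frequency $\xi$. Denoting by $\mathbf e_z$ the spanwise component of $\mathbf e$, we can fix $\phi$ such that
$$
c_*:=2\int_\R|A|^2\,ds\int_\T\Sigma(z)\,\partial_z\mathbf e_z(0,z)\,dz\ne0 .
$$
By \eqref{stress}, $\cR_{33}\rightharpoonup2\Sigma(z)\delta_{y=0}$, and $\cR_{22}$ and $\cR_{23}$ tend to $0$ in $L^1$. Moreover $e^{-\tau\mathbb A}\mathbf e\to\mathbf e$ in $X_\infty$ as $\tau\to0$, and $d^2S\to0$. Hence \eqref{v0} gives $\langle\bv(0),\mathbf e\rangle=\mu c_*+o(1)$. With \eqref{kato},
$$
\Bigl|\int_0^1\langle2yv_2,\phi\rangle\,d\tau\Bigr|\ge|c_*|\mu-C\mu^2-o(1).
$$

On the other hand, we test \eqref{theta} against $\phi$ and integrate over $0\le\tau\le1$. Using \eqref{kato} again,
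$$
\Bigl|\int_0^1\langle2yv_2,\phi\rangle\,d\tau\Bigr|\le C\sup_{0\le\tau\le1}\|\Theta(\tau)\|_{L^2}+o(1).
$$
We finally fix $\mu$ so small that \eqref{kato} holds and $C\mu\le|c_*|/2$. For small $\nu$ there is then $\tau\in[0,1]$ such that $\|\Theta(\tau)\|_{L^2}\ge\sigma_0$, where $\sigma_0>0$ is independent of $\nu$, $N$ and $k$. This is \eqref{th3}, with $T^\nu=t_1+\tau/\nu\le3\nu^{-1}$. Theorem \ref{main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BGM} J. Bedrossian, P. Germain, N. Masmoudi, Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions, \emph{Bull. Amer. Math. Soc.} 56 (2019).

\bibitem{BG} D. Bian, E. Grenier, Instability of shear layers and Prandtl's boundary layers, arXiv:2401.15679.

\bibitem{Chapman} S. J. Chapman, Subcritical transition in channel flows, \emph{J. Fluid Mech.} 451 (2002).

\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin, Z. Zhang, Nonlinear stability for 3-D plane Poiseuille flow in a finite channel, arXiv:2310.11694.

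\bibitem{CWZ} Q. Chen, D. Wei, Z. Zhang, Transition threshold for the 3D Couette flow in a finite channel, arXiv:2006.00721.

\bibitem{EP} T. Ellingsen, E. Palm, Stability of linear flow, \emph{Phys. Fluids} 18 (1975).

\bibitem{GC} M. E. Goldstein, S.-W. Choi, Nonlinear evolution of interacting oblique waves on two-dimensional shear layers, \emph{J. Fluid Mech.} 207 (1989).

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{GGN} E. Grenier, Y. Guo, T. Nguyen, Spectral instability of general symmetric shear flows in a two-dimensional channel, \emph{Adv. Math.} 292 (2016).

\bibitem{GN} E. Grenier, T. Nguyen, $L^\infty$ instability of Prandtl layers, \emph{Ann. PDE} 5 (2019).

\bibitem{HS} P. Hall, F. T. Smith, On strongly nonlinear vortex/wave interactions in boundary-layer transition, \emph{J. Fluid Mech.} 227 (1991).

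\bibitem{Kato} T. Kato, Strong $L^p$-solutions of the Navier-Stokes equation in $\R^m$, with applications to weak solutions, \emph{Math. Z.} 187 (1984).

\bibitem{LHR} A. Lundbladh, D. S. Henningson, S. C. Reddy, Threshold amplitudes for transition in channel flows, in \emph{Transition, Turbulence and Combustion}, Kluwer, 1994.

\bibitem{PSC} J. Philip, A. Svizher, J. Cohen, Scaling law for a subcritical transition in plane Poiseuille flow, \emph{Phys. Rev. Lett.} 98 (2007).

\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy, T. A. Driscoll, Hydrodynamic stability without eigenvalues, \emph{Science} 261 (1993).

\bibitem{Wal1} F. Waleffe, On a self-sustaining process in shear flows, \emph{Phys. Fluids} 9 (1997).

\bibitem{Wal2} F. Waleffe, On transition scenarios in channel flows, notes, University of Wisconsin--Madison.

\end{thebibliography}

\end{document}
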